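\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\hS}{\hat S}
\newcommand{\hP}{\hat P}
\newcommand{\sk}{\smallskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
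\numberwithin{equation}{section}

\begin{document}

\title[Pinching and canonical neighborhoods]{Curvature pinching and canonical neighborhoods for cylindrical solutions to the Ricci flow\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider ancient solutions to the $n$-dimensional Ricci flow which are asymptotic to a round cylinder $S^m\times\R^{n-m}$, for any $m\ge2$. We prove that if the curvature operator is bounded below by $-\delta_nR$, where $\delta_n>0$ is a dimensional constant, then it is nonnegative. The same estimate gives a maximum principle for canonical neighborhoods: if they exist along the parabolic boundary of a region, then they exist inside. In particular, Perelman's canonical neighborhood theorem holds in every dimension for an open set of initial metrics, which contains all metrics that are everywhere close to a cylinder. This includes the bubble-sheet $S^2\times\R^2$ in dimension four.
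\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Ricci flow is \emph{ancient} if its time interval is unbounded from below. Blow-up limits at singularities are of this type, and their study has two steps. One first shows that the limits have nonnegative curvature, and one then classifies the solutions with this property. The present paper concerns the first step.

\begin{definition}[Perelman \cite{Pe}]
A \emph{$\kappa$-solution} is a complete nonflat ancient Ricci flow which has bounded curvature on compact time intervals, has nonnegative curvature operator, and is $\kappa$-noncollapsed on all scales for some $\kappa>0$.
\end{definition}

For the \emph{3-dimensional Ricci flow} the first step is the Hamilton--Ivey estimate \cite{Ha2,Iv}. Perelman \cite{Pe} deduced from it that every point of high curvature has a \emph{canonical neighborhood}, modeled on a $\kappa$-solution. The second step was carried out by Brendle \cite{Br1} in the noncompact case. In the compact case, Angenent, Daskalopoulos and Sesum \cite{ADS} found the asymptotics of the symmetric solutions at the cylinder, and Brendle, Daskalopoulos and Sesum \cite{BDS} proved uniqueness.

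\sk

In \emph{higher dimensions}, canonical neighborhood theorems are known under the assumption of positive isotropic curvature; see \cite{Br2,BT} and the references there. This assumption allows only the neck $S^{n-1}\times\R$. The other round cylinders $S^m\times\R^{n-m}$ lie on the boundary of the cone of nonnegative isotropic curvature, and a small perturbation takes them out of it. The estimates of \cite{BCW} propagate an almost nonnegative lower bound for a short time, but not up to the singular time.

The second step is better understood. The neck case is settled in \cite{BN,BDNS,He}. For the other cylinders there are the examples of Lai \cite{La2} and Haslhofer \cite{Has}, the asymptotics of \cite{DDSZ}, and the work of Deng \cite{De} and Fang \cite{Fa} on 4-dimensional steady solitons. These classification results all assume nonnegative curvature. Without such an assumption, Bamler and Lai \cite{BL2} determined the asymptotics of all ancient cylindrical flows, but their uniqueness theorem again requires a $\kappa$-solution.

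For the \emph{mean curvature flow}, convexity of blow-up limits was first proved for the open class of mean convex flows \cite{HS,Wh}, and only recently for all ancient cylindrical flows \cite{BL1}. The Ricci flow version of the latter statement is the following. In dimension four it is part of a conjecture of Haslhofer \cite{Has}.

\begin{conjecture}\label{conj}
An ancient Ricci flow whose tangent flow at $-\infty$ is a round cylinder is a $\kappa$-solution.
\end{conjecture}

Here and below a \emph{round cylinder} is a shrinking $S^m\times\R^{n-m}$ with $2\le m\le n$. A \emph{limit flow} is an ancient, possibly singular, noncollapsed limit of smooth Ricci flows in the sense of Bamler (see section \ref{sec-limits}). On the set where $R>0$ we use the scale invariant space-time metric $G=Rg+R^2dt^2$. We write $\cP(x,L)$ for the set of points that can be reached from $x$ by a path of $G$-length at most $L$ along which time does not increase.

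\begin{definition}\label{def-canonical}
A \emph{model} is a limit flow with $\Rm\ge0$ whose tangent flow at $-\infty$ is a round cylinder. A space-time point $x$ of a Ricci flow is \emph{$\epsilon$-canonical} if $R(x)>0$ and the following holds after rescaling to $R(x)=1$. There are a point $\bar x$ of a model with $R(\bar x)=1$ and an embedding of $\cP(\bar x,\epsilon^{-1})$, which takes $\bar x$ to $x$ and preserves time differences, under which the metrics and the time vector fields are $\epsilon$-close in $C^{[1/\epsilon]}$. The norms are the scale invariant ones defined by $G$.
\end{definition}

We will see that the time slices of a model are smooth and complete. Hence a model is a $\kappa$-solution as soon as its curvature is bounded on compact time intervals. Our main result is the following, where $I$ is the identity on two-forms.

\begin{theorem}\label{thm-main}
For every $n\ge3$ there is $\delta_n>0$ with the following properties.
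\begin{enumerate}
\item[(i)] Let $(M^n,g(t))$ be a complete ancient Ricci flow, with bounded curvature on compact time intervals, whose tangent flow at $-\infty$ is a round cylinder. If
\begin{equation}\label{eq-pinch}
\Rm\ge-\delta_nR\,I,
\end{equation}
then $(M,g(t))$ is a $\kappa$-solution.
\item[(ii)] More generally, a limit flow whose tangent flow at $-\infty$ is a round cylinder, and which satisfies \eqref{eq-pinch} on its regular part, is a model. In particular it has no singular points before its final time.
\item[(iii)] Let $g(t)$, $t\in[0,T)$, $T<\infty$, be a Ricci flow on a closed $n$-manifold with $\Rm\ge-(\delta_nR+C)I$ for some $C$. Suppose that its rescalings about space-time points $x_i$, at scales $r_i\to0$, converge to a round cylinder. Then for every $\epsilon>0$ the points $x_i$ are $\epsilon$-canonical for large $i$.
\end{enumerate}
\end{theorem}

Part (iii) applies to any sequence which converges to a cylindrical singular point. Our second result has no pinching assumption.

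\begin{theorem}\label{thm-mp}
For every $n\ge3$ and $\epsilon>0$ there is $\eta>0$ with the following property. Let $(M^n,g(t))$, $t\in[0,T]$, be a complete Ricci flow with bounded curvature, and let $\cU\subset M\times[0,T]$ be compact. If every boundary point of $\cU$ in $M\times(-\infty,T]$ is $\eta$-canonical, then every point of $\cU$ is $\epsilon$-canonical.
\end{theorem}

The constant $\eta$ does not depend on the size of $\cU$ or on how large the curvature becomes in it. Let $\rho(x)$ denote the \emph{curvature radius}, the largest $r$ such that $|\Rm|\le r^{-2}$ on the ball $B(x,r)$ in the time slice of $x$. We say that a flow \emph{has canonical neighborhoods} if for each $\epsilon>0$ all points with sufficiently small $\rho$ are $\epsilon$-canonical.

\begin{corollary}\label{cor}
Let $(M^n,g_0)$ be closed, and let $T$ be the first singular time of its Ricci flow.
\begin{enumerate}
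\item[(i)] There is $\eta_n>0$ with the following property. Suppose that for some $m\ge2$ and every $p\in M$ we have $R(p)>0$, and $(M,R(p)g_0,p)$ is $\eta_n$-close in the pointed Cheeger--Gromov sense to $S^m\times\R^{n-m}$. Then the flow has canonical neighborhoods on $[0,T)$.
\item[(ii)] Suppose that $T<\infty$ and that the flow has canonical neighborhoods on $[0,T)$. Then there is $\theta>0$ such that the flow of every metric close to $g_0$ in $C^\infty$ has canonical neighborhoods, as long as it exists and $t\le T+\theta$.
\end{enumerate}
\end{corollary}

Part (i) applies to sphere bundles with small round fibers over arbitrary closed manifolds, and to all their small perturbations. To our knowledge it is the first canonical neighborhood theorem for a full neighborhood of such metrics when $m\le n-2$.

We do \emph{not} prove Conjecture \ref{conj} in full. What we show is that a counterexample must violate \eqref{eq-pinch} at arbitrarily negative times, and that it cannot form inside a region which is enclosed by canonical points. We also do not prove that every model has bounded curvature.

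\sk

The proof uses the cones of B\"ohm and Wilking \cite{BW}, with the \emph{opposite sign} of their parameter. These cones contain the nonzero nonnegative curvature operators in their interior. They are not preserved by the flow, but only one term has the wrong sign, and it is a multiple of $\Ric\wedge\Ric$. We control it by a nonconvex lower bound for the curvature operator in terms of $\Ric\wedge\Ric$. Such a bound fails on $S^m\times S^2$ with a large second factor, and for K\"ahler curvature operators near that of $\mathbb{CP}^1\times\C^k$. The first configuration is excluded by a maximum principle with a determinant penalty. The second is excluded by an integral identity on two-spheres, in the spirit of Siu--Yau \cite{SY} and Micallef--Moore \cite{MM}.

\sk

The \emph{outline} of the paper is as follows. In section \ref{sec-prelim} we collect the equations and the results that we quote. In section \ref{sec-models} we show that the models form a compact set, and that their curvature operators vanish only along flat factors. Section \ref{sec-pinching} contains the pinching estimate, and section \ref{sec-proofs} the proofs of the results above. A volume comparison for incomplete manifolds is proved in the appendix.

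\section{Preliminaries}\label{sec-prelim}

\subsection{The evolution of the curvature operator}
We use the conventions of \cite{BW}. We write $A[\phi]=A(\phi,\bar\phi)$ for the quadratic, or Hermitian, form of $A$, so that $\Rm[e_1\wedge e_2]$ is a sectional curvature. Let $D_t$ be the time derivative in Uhlenbeck's gauge and $\Box=D_t-\Delta$. Then
\[
\Box\Rm=2Q(\Rm),\qquad Q(A)=A^2+A^\#,\qquad \Box R=2|\Ric|^2 .
\]
The associated bilinear forms satisfy $A\#B\ge0$ for $A,B\ge0$, and
\begin{equation}\label{eq-sharp}
\bigl((\omega\otimes\omega)\#B\bigr)[\phi]=\tfrac12B[\ad_\omega\phi],\qquad Q(\Rm,I)=\Ric\wedge\id .
\end{equation}
If $A\ge0$ is an algebraic curvature operator, then $A[u\wedge v]\le|u|^2\Ric(A)[v]$, and the first Bianchi identity gives
\begin{equation}\label{eq-bianchi}
|A(u,u',v,v')|\le\sqrt{A[u\wedge v]\,A[u'\wedge v']}+\sqrt{A[u'\wedge v]\,A[u\wedge v']}.
\end{equation}

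\subsection{The cones from \cite{BW}}
For small $\delta>0$ put $b=-\delta$ and $2a=2b+(n-2)b^2$. Define the algebraic curvature operator $S=S_\delta$ by
\begin{equation}\label{eq-S}
\Rm=S+2b\,P_0\wedge\id+\tfrac{2a}n(\tr P)\,I,\qquad P=\Ric(S),
\end{equation}
where $P_0$ is the traceless part of $P$. Solving for $S$ gives
\[
S=\Rm+\bigl(2\delta+O(\delta^2)\bigr)\Ric\wedge\id+\bigl(1+\tfrac2n+O(\delta)\bigr)\delta^2R\,I,
\]
where the error terms are scalars. Thus, if $R>0$, the bound $\Rm\ge-\delta^2RI$ implies $S_\delta>0$. Theorem 2 of \cite{BW} is an algebraic identity, valid for either sign of $b$. It yields
\begin{equation}\label{eq-evolS}
\begin{gathered}
\Box S=2Q(S)+2D,\\
D=2a\,P\wedge P+2b^2P_0^2\wedge\id+\frac{2-4b-n(n-2)b^2}{n+2n(n-1)a}\,b^2|P_0|^2I .
\end{gathered}
\end{equation}
In particular, where $S\ge0$ we have
\begin{equation}\label{eq-D}
-2\delta\,P\wedge P+\tfrac1n\delta^2|P_0|^2I\ \le\ D\ \le\ C\delta^2R^2I .
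\end{equation}

\subsection{Limit flows}\label{sec-limits}
Consider complete Ricci flows of bounded curvature on intervals $[-T_i,0]$ with $T_i\to\infty$. Equip them with conjugate heat kernels $\nu$ based at time $0$, whose Nash entropies $\cN(1)$ are bounded below. A \emph{limit flow} is an $\mathbb F$-limit of such a sequence. We use the following results of Bamler \cite{Ba1,Ba2,Ba3}; see \cite{Ba4} for the noncompact case.

\begin{enumerate}
\item[(B1)] Limit flows are stable under rescaling and change of base point. They form a compact metrizable set when $\cN(1)$ is bounded below. The regular part is a Ricci flow space-time, on which convergence is smooth. Its time slices are connected and dense, and carry their length metric. The entropy $\cN_x(\tau)$ is nonincreasing in $\tau$ and continuous under convergence, and its limit $\cN_\infty$ does not depend on $x$. We have $R\ge0$ and $\int R\,d\nu_{-\tau}\le n/(2\tau)$. The measure $\nu_{-\tau}$ has variance at most $C_n\tau$ about some point $z_\tau$, called a \emph{center}.
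\item[(B2)] If $\cN_x(r^2)\ge-c_n$, then $\rho(x)\ge c_nr$. We have $\vol B(x,r)\le Ce^{\cN_x(r^2)}r^n$, and $\cN_x(\tau)$ changes by a bounded amount if $x$ is moved to a point within distance $C\sqrt\tau$ of $z_\tau$. Under a lower entropy bound, $\vol B(x,\rho(x))\ge c\rho(x)^n$, and $|\Rm|\le C\rho(x)^{-2}$ on the two-sided parabolic neighborhood of size $c\rho(x)$.
\item[(B3)] For almost every time, $\rho^{-p}$ is integrable over bounded subsets of the time slice for all $p<4$.
\item[(B4)] A limit flow with constant entropy is a shrinking soliton. This applies to tangent flows, and to tangent flows at $-\infty$ if $\cN_\infty>-\infty$. On a soliton $R$ is locally bounded. If the soliton has a singular point, then some iterated tangent flow is a singular Ricci flat cone $\R^j\times C(Z)$, with $Z$ smooth and connected and $\dim Z\ge3$.
\end{enumerate}

By Munteanu and Wang \cite{MW}, a complete smooth shrinking soliton with $\Rm\ge0$ is a finite quotient of $N\times\R^k$, where $N$ is a point or a compact simply connected symmetric space. Only finitely many of these satisfy a given lower entropy bound. The entropy of a round cylinder increases with $m$, and it equals $\log(2/e)>\log\frac12$ for $m=2$.

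\section{The structure of the models}\label{sec-models}

For $\delta\ge0$, call a sequence of pointed flows \emph{$\delta$-admissible} if there are $\tau_i\to\infty$ with two properties. The rescalings by $\tau_i^{-1}$ converge to a round cylinder, and every subsequential limit of rescalings by factors in $[\tau_i^{-1},1]$ satisfies $\Rm\ge-\delta RI$. Let $\cC_\delta$ be the set of limits of $\delta$-admissible sequences.

The set $\cC_\delta$ is invariant under rescaling and change of base point, and its members have $\cN_\infty\ge\log(2/e)$. By a diagonal argument, a limit of members of $\cC_{\delta_j}$ with $\delta_j\to\delta$ belongs to $\cC_\delta$. A limit flow with $\Rm\ge-\delta RI$ and a cylindrical tangent flow at $-\infty$ belongs to $\cC_\delta$, as the constant sequence shows. Our goal in this section is the following result.

\begin{theorem}\label{thm-models}
Every non-Euclidean member of $\cC_0$ is a model. The time slices of a model are smooth and complete. The universal cover of each of them is $N^d\times\R^{n-d}$, where $d\ge2$ and $N$ has positive curvature operator, and $N$ is compact if $d=2$. The set of pointed models with $R(x)=1$ is compact under smooth convergence on the sets $\cP(x,L)$.
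\end{theorem}

\subsection{Smoothness}

\begin{lemma}\label{lem-solitons}
Every soliton in $\cC_0$ is smooth and of the form $N\times\R^k$, with $N$ a point or a compact simply connected symmetric space.
\end{lemma}

\begin{proof}
A cone as in (B4) would be flat, because $\Rm\ge0$. Hence $Z$ would be a nontrivial quotient of a round sphere, and the entropy would be at most $\log\frac12$. So the soliton is smooth. The same bound excludes nontrivial quotients of $N\times\R^k$.
\end{proof}

\begin{proposition}\label{prop-smooth}
The time slices of a non-Euclidean member of $\cC_0$ are smooth and complete. For each $L$ there is $\sigma(n,L)>0$ such that $\rho\ge\sigma\rho(x)$ on $B(x,L\rho(x))$. Moreover $R\ge c_n\rho^{-2}$.
\end{proposition}

\begin{proof}
We first claim that for each $\eta>0$ there is $A$ with the following property. For every regular point $y$ there is $s\in[\rho(y),A\rho(y)]$ with $\vol B(y,s)\le\eta s^n$.

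If not, take counterexamples $y_i$ with $\rho(y_i)=1$ and $A_i\to\infty$. The entropy is monotone and bounded. So there are $s_i\to\infty$ with $s_i\le A_i$ such that the flows based at $y_i$, rescaled to $s_i=1$, converge to a soliton. By (B2) and Lemma \ref{lem-solitons} it is $N\times\R^k$ with $\dim N\ge2$. Fix a small $\theta>0$. For $y'\in B(y_i,1)$, the conjugate heat kernel of $y'$ gives mass at least $\frac12$ to the ball $B(z_\theta,3)$ at time $-\theta$. Since $R\ge0$, the integral of the heat kernel over $y'$ is at most $1$. Hence
\[
\vol B(y_i,1)\le2\vol B(z_\theta,3)\le C\theta
\]
for large $i$. This proves the claim.

At almost every time, Lemma \ref{lem-BG} applies to the regular part of the slice, by (B1)--(B3). If $\rho(x)=1$ and $y\in B(x,L)$ is regular, it gives $\vol B(y,s)\ge c(L+1)^{-n}s^n$ for $s\le1$. By the claim, $\rho(y)\ge\sigma(n,L)$. This estimate passes to all times by continuity along compact paths in the regular part. The regular part of each slice is therefore complete, so it is the whole slice.

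Now consider a sequence of flows with $\rho(x_i)=1$ at the base points, which converges to a member of $\cC_0$. The estimate just proved, applied at times close to $0$, and (B2) show that the convergence is smooth on bounded sets up to and including time $0$. If $R(x_i)\to0$, then the limit is flat by the strong maximum principle, which contradicts $\rho(x_i)=1$.
\end{proof}

Since $\Ric\ge0$, distances do not increase along worldlines. Together with Proposition \ref{prop-smooth}, this shows that worldlines extend forward to all times before the final one.

\subsection{Holonomy}

\begin{lemma}\label{lem-holonomy}
The universal cover of a time slice of a model is $N^d\times\R^{n-d}$, where $d\ge2$ and $N$ has positive curvature operator. If $d=2$, then $N$ is compact.
\end{lemma}

\begin{proof}
We may assume that the slice is at time $0$ and contains the base point $x$. By Hamilton's strong maximum principle \cite{Ha1}, the image of $\Rm$ on each slice is the holonomy algebra, and it can only grow along worldlines. Extend a parallel tensor $T$ on the universal cover at time $0$ backward by $D_tT=0$. Then $D_t\nabla T=\Ric*\nabla T+(\operatorname{div}\Rm)\cdot T$, and the last term vanishes. So $T$ is parallel at all earlier times. At time $-\tau$, as $\tau\to\infty$, its rescalings near the center $z_\tau$ subconverge to a parallel tensor on $S^m\times\R^{n-m}$.

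Suppose that the cover is a product of two nonflat factors. One of the two distributions converges to a subspace of $\R^{n-m}$. Its leaf through $z_\tau$ contains an almost Euclidean ball of radius $r$ with $r/\sqrt\tau\to\infty$, and it evolves by the Ricci flow with $\Rm\ge0$. We use the following local consequence of \cite[11.6]{Pe}; see \cite{CW,La1}. If the balls $B_t(p,r)$ about a worldline are relatively compact and have $\Rm\ge0$ during a time $\tau\le cr^2$, and the first of them has at least half the Euclidean volume, then $|\Rm|\le C/\tau$ on $B(p,r/4)$ at the end. By the closeness to the cylinder, the worldline of $z_\tau$ passes within $C\sqrt\tau$ of $z_{\tau/2}$. Summing over dyadic scales, it passes within $C\sqrt\tau$ of $x$. Letting $\tau\to\infty$, we find that the curvature of this factor vanishes at $x$. By the strong maximum principle the factor is flat, a contradiction.

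So the cover is $N^d\times\R^{n-d}$, where $N$ is irreducible and $R>0$. The limit of $TN$ contains $TS^m$. If $d=2$, the leaves near $z_\tau$ are closed, and so $N$ is compact. By Berger's theorem, $N$ has holonomy $SO(d)$, or is Einstein, or is K\"ahler. In the first case $\Rm>0$ on $N$. In the second case $N$ is compact and shrinks homothetically, by backward uniqueness \cite{Ko}. It is then a factor of the tangent flow, hence round.

In the third case the limit of the complex structure preserves $TS^m$. So $m=2$, and the cross-sections near $z_\tau$ are spheres on which $c_1(TN)=\pm2$. Following worldlines, we obtain such a sphere at time $0$. If $N$ were noncompact, its soul would split off \cite{No}, so $N$ would be contractible. Thus $N$ is compact. By \cite{CC} it is symmetric, which is the second case, or biholomorphic to $\mathbb{CP}^{d/2}$. Then $d/2+1$ divides $2$, so $d=2$.
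\end{proof}

\subsection{The conclusion of the proof of Theorem \ref{thm-models}}
It remains to show that every nonflat soliton in $\cC_0$ is a round cylinder. The other assertions then follow from Proposition \ref{prop-smooth}, its proof, and Lemma \ref{lem-holonomy}.

\begin{proof}[Proof of Theorem \ref{thm-models}]
Suppose that $X=N^d\times\R^k$ is a counterexample of least entropy. Choose a $0$-admissible sequence converging to $X$. Fix a small $\epsilon>0$, and let $\tau_i'\ge1$ be the first scale at which the distance of the rescaled flow from $X$ equals $\epsilon$. Then $\tau_i'\to\infty$. Let $\cY$ be a limit at the scales $\tau_i'$. It is $\epsilon$-close to $X$ at all scales $\tau\le1$, and its entropy is everywhere at most that of $X$. It is not a soliton, because no soliton has distance exactly $\epsilon$ from $X$. Hence $\cY\in\cC_0$, and its tangent flow at $-\infty$ has smaller entropy than $X$. By minimality, $\cY$ is a model.

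On $X$, let $\Pi$ be the projection onto $\Lambda^2TN$ and $\Pi'=I-\Pi$. On $\cY$, define $B$ to be $1$ on the two-forms of the span of the top $d$ eigenvectors of $\Ric$, and $-1$ on their orthogonal complement. In the charts given by the closeness to $X$,
\[
\tfrac12\Pi-2\Pi'\le B\le2\Pi-\tfrac12\Pi' .
\]
Fix a large $L$. For $\tau\le1$ let $\mu(\tau)$ be the largest number such that $\tau\Rm\ge\mu B$ on $B(z_\tau,L\sqrt\tau)$ at time $-\tau$. By Lemma \ref{lem-holonomy} we have $B=-1$ on the kernel of $\Rm$, so $\mu(1)>0$. We claim that there are $\theta,\mu_0>0$, independent of small $\epsilon$, such that
\begin{equation}\label{eq-growth}
\mu(\theta\tau)\ge2\min\{\mu(\tau),\mu_0\}.
\end{equation}
This implies $\mu(\tau)\ge\mu_0$ for some $\tau$. But $N$ is not round, so its curvature operator has a kernel in $\Lambda^2TN$. Hence $\mu<\mu_0$ if $\epsilon$ is small, a contradiction.

To prove \eqref{eq-growth}, rescale to $\tau=1$ and set $\cL=\Box-4Q(\Rm,\cdot)$. On $X$, \eqref{eq-sharp} gives $4Q(\Rm,\Pi)=2\Pi/|t|$ and $4Q(\Rm,\Pi')\le\Pi'/|t|$. Let $\chi$ be the first Dirichlet eigenfunction of the ball of radius $L/2$ in $\R^k$, with maximum $1$. We may assume that its eigenvalue is at most $\frac12$. Then
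\[
\tilde B=\tfrac14\chi|t|^{-3/2}\,\Pi-2|t|^{-1}\,\Pi'-\theta^3|t|^{-3}I
\]
satisfies $\cL\tilde B\le-\theta^3I$ on $X$ for $t\in[-1,-\theta]$. For small $\epsilon$, half of this bound holds on $\cY$.

Put $\mu=\min\{\mu(1),\mu_0\}$ and $T=\Rm-\mu\tilde B$. Then $T>0$ on the parabolic boundary. At a first null vector $\phi$ of $T$ we would have
\[
0\ge(\Box T)[\phi]=\bigl(2Q(T)-\mu\cL\tilde B-2\mu^2Q(\tilde B)\bigr)[\phi]>0,
\]
provided that $\mu_0$ is small in terms of $\theta$. So $\Rm\ge\mu\tilde B$. Since $\Rm\ge0$, also $\Rm\ge\mu\tilde B/4$. For small $\theta$ we have $\chi\ge\frac12$ on $B(z_\theta,L\sqrt\theta)$, and there $\theta\tilde B/4\ge4\Pi-\Pi'\ge2B$. This proves \eqref{eq-growth}.
\end{proof}

\section{The pinching estimate}\label{sec-pinching}

This section is local, and applies to any Ricci flow space-time. At $\epsilon$-canonical points with small $\epsilon$ we have $|\nabla^j\Rm|\le C_jR^{1+j/2}$ for all $j$, by Theorem \ref{thm-models} and Shi's estimates. We will prove the following.

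\begin{theorem}\label{thm-strict}
There are $\epsilon_0,\delta_0>0$, depending only on $n$, with the following property. If $0<\delta\le\delta_0$, all points of $\cP(x,\delta^{-1})$ are $\epsilon_0$-canonical, and $S_\delta\ge0$ on this set, then $S_\delta(x)>0$.
\end{theorem}

For a small number $f>0$ we write
\[
\hS=S+fR\,I,\qquad \hP=\Ric(\hS).
\]
The main step is a nonconvex lower bound for $\hS$.

\begin{proposition}\label{prop-key}
There are $\epsilon_0,f_0>0$ with the following property. Let $\delta^{3/2}\le f\le f_0$. Suppose that all points of $\cP(x,|\log f|^3)$ are $\epsilon_0$-canonical, and that
\begin{equation}\label{eq-H}
S\ge0,\qquad R\,\hS\ge\delta^{1/2}P\wedge P
\end{equation}
on this set. Then $R\,\hS\ge f^{1/10}P\wedge P$ at $x$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm-strict}, assuming Proposition \ref{prop-key}]
For $f=\delta^{1/2}$ the second inequality in \eqref{eq-H} is trivial. Multiplying $f$ by $\delta^{1/3}$ decreases $\hS$ at most by that factor. So the conclusion for $f=\delta^{1/2}$ gives \eqref{eq-H} for $f=\delta^{5/6}$, and the conclusion for this value gives \eqref{eq-H} for $f=\delta^{7/6}$. Each step shrinks the neighborhood by $O(|\log\delta|^3)$.

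Suppose that $\phi$ is a unit null vector of $S(x)$, and normalize $R(x)=1$. The conclusion for $f=\delta^{7/6}$ gives $(P\wedge P)[\phi]\le\delta^{21/20}$. By Theorem \ref{thm-models}, a model whose curvature operator has a null vector has a flat factor. By compactness, $|P_0|\ge c_n$ at $x$ if $\epsilon_0$ and $\delta_0$ are small. Now \eqref{eq-evolS} and \eqref{eq-D} yield
\[
0\ge(\Box S)[\phi]\ge-4\delta^{41/20}+c\,\delta^2>0,
\]
which is absurd.
\end{proof}

We prove Proposition \ref{prop-key} by contradiction. For the rest of the section we consider a sequence which satisfies its hypotheses with $\epsilon_0\to0$ and $f\to0$. We normalize $R(x)=1$, put $x$ at time $0$, suppress the index, and pass to subsequences freely. The flows converge to a model. We write
\[
A\preceq B
\]
if for every $c>0$ we eventually have $A\le f^{-c}B$, uniformly on the region under consideration. We write $A\asymp B$ if also $B\preceq A$. It suffices to prove
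\begin{equation}\label{eq-goal}
\hS\succeq\hP\wedge\hP\qquad\text{at }x.
\end{equation}
From \eqref{eq-sharp}, \eqref{eq-evolS}, \eqref{eq-D} and \eqref{eq-H} we have, for unit vectors $v$,
\begin{equation}\label{eq-basic}
\begin{gathered}
\Box\hS\ge2S^\#-4\delta^{1/2}R\,\hS,\qquad \hS^\#\le S^\#+CR\,\hS,\\
(\Box\hP)[v]\le2\langle S(v,\cdot,v,\cdot),P\rangle+CfR^2 .
\end{gathered}
\end{equation}

\subsection{Approximate symmetry of the curvature operator}
We use two consequences of Taylor's formula, for tensors all of whose derivatives are bounded along the sequence. First, if such a tensor is $\preceq f^\beta$ on a cube of size $\succeq1$, then so are its derivatives. We call this \emph{interpolation}. Second, if such a function is at least $f^2$, then its value at a point is $\preceq$ its integral over any cube or interval of size $\succeq1$ containing the point. Both follow from the equivalence of norms on polynomials of degree $j$, on cubes of size $f^{C/j}$, with $j$ large.

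\begin{lemma}\label{lem-source}
Let $H\ge f^2$ and $H'\ge0$ be quadratic forms on a bundle with a metric connection, over a backward parabolic neighborhood of $y$ of size $\succeq1$. Suppose that $\Box H\ge H'-CH$, and that $H'$ and the connection have bounded derivatives. Then $H'\preceq H$ at $y$. In particular
\begin{equation}\label{eq-sharpbound}
\hS^\#\preceq\hS .
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be a spatial cutoff function which equals $1$ near $y$. Let $m(s)\ge0$ be the value at $y$ of the solution of the Dirichlet problem for $\Box$ which starts a time $s$ earlier with data $\chi H'$. Then $m(0)=H'(y)$. The $j$-th derivative of $m$ is obtained in the same way from $(-\Box)^j(\chi H')$, so it is $\preceq1$. By the maximum principle, $H(y)\ge c\int_0^\tau m$. Taylor's formula gives $m(0)\preceq\tau^{-1}\int_0^\tau m+\tau^j$. Take $\tau=f^{2/j}$ with $j$ large. The last assertion follows from \eqref{eq-basic}.
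\end{proof}

The next lemma is algebraic.

\begin{lemma}\label{lem-algebra}
There is $q=q(n)$ with the following property. Consider a bounded sequence of algebraic curvature operators $A>0$, and numbers $\Lambda\ge1$ with $A^\#\le\Lambda A$. Let $e_1,\dots,e_d$ be orthonormal, $d\ge2$. Suppose that for $2\le j\le d$ there are two-forms $\omega_j\to e_1\wedge e_j$ with $\Lambda A\ge\omega_j\otimes\omega_j$. Then there are subspaces $E'\to\operatorname{span}(e_1,\dots,e_d)$ such that the average $\bar A$ of $A$ over $SO(E')$ satisfies
\[
C^{-1}\Lambda^{-q}\bar A\le A\le C\Lambda^q\bar A .
\]
If $d=2$, then $E'$ is the invariant plane of $\omega_2$ with the largest eigenvalue.
\end{lemma}

\begin{proof}
Call a bounded sequence of two-forms $\omega$ \emph{tame} if the operator norm of $\ad_\omega$ with respect to the inner product $A$ is at most $C\Lambda^{q'}$, with $q'$ depending only on $n$. The $\omega_j$ are tame by \eqref{eq-sharp}. Brackets and bounded linear combinations of tame forms are tame.

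Suppose that $\omega$ is tame and converges to a simple unit form. Let $\sigma$ be the unit form of its invariant plane with the largest eigenvalue. The spectrum of $\ad_\omega$ clusters at $0$ and $\pm i$, and $\ad_\sigma=h(\ad_\omega)$, where $h$ is the locally constant function with these three values. By the Cauchy formula and the Cayley--Hamilton theorem, $h(\ad_\omega)$ is a polynomial in $\ad_\omega$ of bounded degree with bounded coefficients. So $\sigma$ is tame. Applying this to $\omega_2$ gives a plane $E_2$ with $\Lambda^2E_2$ tame.

Suppose that $\Lambda^2E_j$ is tame. Subtract from $\omega_{j+1}$ its component in $\Lambda^2E_j$, and apply the Casimir operator of $\mathfrak{so}(E_j)$. This shows that the component of $\omega_{j+1}$ in $E_j\wedge E_j^\perp$ is tame. The associated simple form is $e\wedge e'$ with $e\in E_j$ and $e'\perp E_j$. Together with $\Lambda^2E_j$ it generates $\Lambda^2E_{j+1}$, where $E_{j+1}=E_j\oplus\R e'$.

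Put $E'=E_d$. For bounded $\omega\in\Lambda^2E'$, the operator $\exp(\ad_\omega)$ is again a bounded polynomial in $\ad_\omega$. So $SO(E')$ acts with $A$-norm at most $C\Lambda^{q/2}$.
\end{proof}

Let $F'=E'^\perp$. By Schur's lemma and the first Bianchi identity, $E'\wedge F'$ is $\bar A$-orthogonal to $\Lambda^2E'\oplus\Lambda^2F'$. Moreover $\bar A[e\wedge v]=|e|^2\alpha[v]$ for $e\in E'$, $v\in F'$ and some form $\alpha$ on $F'$. If $d\ge3$, then
\begin{equation}\label{eq-blocks}
\bar A=k\,I_{\Lambda^2E'}\oplus(g_{E'}\otimes\alpha)\oplus\bar A|_{\Lambda^2F'}
\end{equation}
for a number $k>0$.

\subsection{The mixed sectional curvatures}
We next show that the Ricci curvature in any direction is accounted for, up to a factor $\preceq1$, by the planes containing a direction of large Ricci curvature.

\begin{proposition}\label{prop-mixed}
On $\cP(x,L)$, for any fixed $L$, we have
\[
\hP[v]\preceq\sum_i\hS[v\wedge w_i]
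\]
for all vectors $v$, and all subspaces $W$ with orthonormal basis $w_i$ and $\tr_{W^\perp}\hP\le R/8$.
\end{proposition}

\begin{proof}
For a unit vector $v$ and a subspace $W$ put
\[
p=\hP[v],\qquad s=\sum_i\hS[v\wedge w_i],\qquad u=\tr_{W^\perp}\hP+fR,\qquad \eta=u/R .
\]
We only consider pairs with $\eta<\frac14$. The eigenvalues of $\hP$ are at most $\frac12\tr\hP$. Hence $\dim W\ge2$ and $fR\le s\le p$. Fix a small $\theta>0$, and then $\kappa>0$ small in terms of $\theta$ and $n$. With $q$ from Lemma \ref{lem-algebra}, define
\[
\Phi=\log\frac{p^{1+\theta}}{s\,u^{\theta/2}R^{\theta/2}}+4q\log\bigl(\tfrac14-\eta\bigr)-\kappa\log\det\frac{\hS}R .
\]
We have $\Phi\le\log(p/s)+\theta|\log f|+C$. If $\eta\le\frac17$, then also $\Phi\ge\log(p/s)-\theta|\log f|-C$. Since $\theta$ is arbitrary, it suffices to show that $\Phi\le2\theta|\log f|$ on $\cP(x,L)$ eventually.

Suppose not. Start from a point where this fails. If the maximum of $\Phi$ over $(v,W)$ increases by at least $\kappa$ somewhere in a backward parabolic neighborhood of size $cR^{-1/2}$, move there and repeat. Since $\Phi\le C|\log f|$, this stops after $O(|\log f|)$ steps. Subtracting $2\kappa$ times a fixed barrier function for the last neighborhood, we obtain an interior maximum of the modified function at some $(y,v,W)$. There $s/p\to0$. Normalize $R(y)=1$. Extend $v$ and $W$ by parallel transport, radially in space and along worldlines.

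Put $\Omega=|\hS^{-1/2}(\nabla\hS)\hS^{-1/2}|$. By \eqref{eq-basic},
\[
\Box\log\det\hS=\tr(\hS^{-1}\Box\hS)+\Omega^2\ge2\tr(\hS^{-1}S^\#)+\Omega^2-C .
\]
Since $\eta$ is nonnegative with bounded Hessian, $|\nabla\eta|\le C\sqrt\eta$. At the maximum,
\[
(1+\theta)\nabla\log p=\nabla\log s+\tfrac\theta2\nabla\log u+\tfrac\theta2\nabla\log R+\xi,
\]
where $|\xi|\le C\sqrt\eta\,(\frac14-\eta)^{-1}+C\kappa(\Omega+1)$. By the Cauchy--Schwarz inequality,
\begin{align*}
(1+\theta)|\nabla\log p|^2&-|\nabla\log s|^2-\tfrac\theta2|\nabla\log u|^2-\tfrac\theta2|\nabla\log R|^2\\
&\le2\langle\nabla\log R,\xi\rangle+\tfrac2\theta|\xi|^2
\le\kappa\Omega^2+C\kappa+C_\theta\sqrt\eta\,\bigl(\tfrac14-\eta\bigr)^{-2}.
\end{align*}
For the reaction terms, \eqref{eq-basic} gives $\Box s\ge-o(1)s$ and $\Box u\ge-o(1)u$, and we have $\Box R\ge2/n$. Since $P$ is at most twice its block diagonal part with respect to $W\oplus W^\perp$, we also get $\Box p\le C(s+\eta p)$. Finally,
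\[
\Box\log\bigl(\tfrac14-\eta\bigr)\le C\sqrt\eta\,\bigl(\tfrac14-\eta\bigr)^{-2}.
\]
We add these terms, using $\Box\log h=h^{-1}\Box h+|\nabla\log h|^2$ and $\Box\Phi\ge-C\kappa$. The result is
\begin{equation}\label{eq-atmax}
\frac\theta{2n}+2\kappa\tr(\hS^{-1}S^\#)\le o(1)+C_\theta\sqrt\eta\,\bigl(\tfrac14-\eta\bigr)^{-2}.
\end{equation}
Thus $\eta$ is bounded away from zero, and $\hS^\#\le\Lambda\hS$ at $y$ with $\Lambda=C(\frac14-\eta)^{-2}$.

By Theorem \ref{thm-models}, $\hS(y)$ converges to an operator which is positive on $\Lambda^2E$ and zero on its complement, for some subspace $E$. Lemma \ref{lem-algebra} gives subspaces $E'\to E$ and an average $\bar A$. Write $v=v'+v''$ with $v'\in E'$ and $v''\in F'$. Since $\eta<\frac14$, the projection of $W$ to $E'$ has two singular values which are bounded below. The components of the $v\wedge w_i$ in $E'\wedge F'$ give
\[
\textstyle\sum_i\bar A[v\wedge w_i]\ge c\,\alpha[v'']-C|v'|^2 .
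\]
The other components give the lower bound $c|v'|^2-o(1)\alpha[v'']$, where the cross term that occurs for $d=2$ is estimated by \eqref{eq-bianchi}. Hence
\[
\textstyle\sum_i\bar A[v\wedge w_i]\ge c\,(|v'|^2+\alpha[v'']).
\]
Up to a constant, the right side bounds the same sum taken over a basis of $E'$.

So replacing $W$ by $E'$ multiplies $s$ by at most $C(\frac14-\eta)^{-4q}$, while the new value $\eta'$ of $\eta$ tends to zero. This raises $\Phi$ by at least $\frac\theta2\log(\eta/\eta')-C\to\infty$, which contradicts the maximality of $(y,v,W)$.
\end{proof}

\subsection{The bubble-sheet region}
Now suppose that the Ricci tensor of the limit model has rank two at $x$. After passing to a cover, the slices converge to $N^2\times\R^{n-2}$, where $N$ is a sphere. Put $\ell=|\log f|$. We work on the \emph{windows}
\[
\cW(L)=B(x,L)\times[-L/\ell,0],
\]
with $L$ fixed but arbitrary. There the tangent bundle splits as $E\oplus F$, where $E$ is spanned by the top two eigenvectors of $\hP$. Let $\lambda=\tr_F\hP$.

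\begin{proposition}\label{prop-sheet}
Suppose that $\lambda(x)\le f^{2c}$ for a fixed $c\in(0,\frac16]$. Let $e=(e_1+ie_2)/\sqrt2$, where $e_1,e_2$ is an orthonormal basis of $E$. Then at $x$ we have $\hS[\zeta\wedge e]\succeq\hP[\zeta]$ for all $\zeta\in F\otimes\C$.
\end{proposition}

For the proof we need a Harnack inequality without time lag.

\begin{lemma}\label{lem-harnack}
Let $u_1,u_2$ be functions with bounded derivatives, such that on every window $f^2\le u_1\le u_2\preceq u_1\le C$, $\Box u_1\ge-Cu_1$ and $\Box u_2\le Cu_2$. Then $u_1\asymp u_1(x)$ on every window.
\end{lemma}

\begin{proof}
Let $z,z'\in\cW(L)$ and $\sigma\gg L$. Let $\sigma_z/\ell$ be the time from $-\sigma/\ell$ to $z$, so that $\sigma_z=\sigma+O(L)$. We use the sharp short time Gaussian bounds for the Dirichlet heat kernel of $B(x,\sigma)$. The lateral boundary contributes $O(f^{\sigma/C})$, which is negligible. So there is a point $y$ at time $-\sigma/\ell$ with
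\[
u_2(z)\preceq f^{d(z,y)^2/4\sigma_z}\,u_2(y),
\]
and necessarily $d(z,y)^2\le C\sigma$. The lower Gaussian bound and Taylor's formula give
\begin{equation}\label{eq-lower}
u_1(z')\succeq f^{d(z',y)^2/4\sigma_{z'}}\,u_1(y).
\end{equation}
The two exponents differ by $O(L/\sqrt\sigma)$, and $\sigma$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-sheet}]
\emph{Step 1: differential inequalities on $F$.} Let $\nabla^F$ and $\Box^F$ be the induced operators on $F$, and let $\II V=(\nabla V)^E$. For $V\in F$ we have
\begin{equation}\label{eq-null}
|\hS(\cdot,\cdot,\cdot,V)|^2\le C\lambda\,\hP[V].
\end{equation}
For the components with a second entry in $F$, this follows from the Cauchy--Schwarz inequality and \eqref{eq-bianchi}. The remaining components are sums of those, because $\hP(V,E)=0$ and $\dim E=2$. Differentiating $\hP(F,E)=0$ gives
\[
(\Box^F\hP|_F)[V]=(\Box\hP)[V]+2\hP[\II V]-2\langle\II\hP V,\II V\rangle .
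\]
Since $-C\hP\le\Box\hP\le C\hP$, we obtain
\begin{equation}\label{eq-super}
\Box^F\hP|_F\ge C^{-1}\II^*\II-C\hP|_F .
\end{equation}
Lemma \ref{lem-source} then gives $|\II V|^2\preceq\hP[V]$.

Let $TV=(\nabla\Rm)(\cdot,\cdot,\cdot,V)$. By the second Bianchi identity, $|TV|$ also bounds $\nabla_V\Rm$. We have $\Box\nabla\Rm=\Rm*\nabla\Rm$, and the projection $\pi$ onto $F$ is a smooth function of $\Ric$. The resolvent formula bounds $|(\nabla\pi)V|$ and $|(\Box\pi)V|$ by $C(|TV|+|\Rm V|)$. Hence the same bound holds for $|(\Box^FT)V|$. As $|\Rm V|^2\le C\hP[V]$, the form $Y[V]=\hP[V]+|TV|^2$ satisfies
\begin{equation}\label{eq-sub}
\Box^FY\le CY .
\end{equation}

Since $\hS\ge0$, we have $|\nabla\hS|\le C\sqrt\lambda$ on the orthogonal complement of $\Lambda^2E$. The argument for \eqref{eq-null} then gives $|T|^2\le C(\lambda+|\II|^2)\preceq\lambda$. So Lemma \ref{lem-harnack} applies to $\lambda$ and $\tr Y$. On every window, therefore, $\lambda\preceq f^{2c}$, and all derivatives of $\pi$ are $\preceq f^c$.

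\sk

\emph{Step 2: an almost parallel section.} Let $|\zeta|=1$, and choose $\beta_0\in[0,1]$ with $\hP[\zeta]\asymp f^{\beta_0}$. A \emph{transport} of $\zeta$ is its $\nabla^F$-parallel transport along a space-time curve whose length is bounded with respect to $g+\ell^2dt^2$. We claim that $\hP[V]\asymp f^{\beta_0}$ for all transports $V$.

Suppose that $\hP[V]\preceq f^\beta$ for all transports, where $\beta\le\beta_0$. This is true for $\beta=0$. By \eqref{eq-S}, \eqref{eq-null} and $\delta\le f^{2/3}$, we have $|\Rm V|\preceq f^{\beta/2+c}$. By the Gauss equation and interpolation, the same bound holds for the space-time curvature of $\nabla^F$ applied to $V$. The limit is simply connected, so two transports to the same point differ by $\preceq f^{\beta/2+c}$. A partition of unity now gives a section $V$ of $F\otimes\C$ on any window, with $V(x)=\zeta$, which agrees with all transports up to this error. It satisfies
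\begin{equation}\label{eq-V}
|\nabla^FV|+|D_t^FV|+|\hS(\cdot,\cdot,\cdot,V)|\preceq f^{\beta/2+c},\qquad |\nabla V|+|D_tV|\preceq f^{\beta/2},
\end{equation}
and the derivatives of these quantities obey the same bounds.

In particular $|TV|\preceq|\II V|+f^{\beta/2+c}$. The functions $\hP[V]$ and $Y[V]$ satisfy the scalar forms of \eqref{eq-super} and \eqref{eq-sub}, up to errors $\preceq f^{\beta+c}$. After adding $f^{\beta+c/2}$ to both, Lemma \ref{lem-harnack} gives
\[
\hP[V]+f^{\beta+c/2}\asymp f^{\beta_0}+f^{\beta+c/2}.
\]
After finitely many such steps we reach $\beta=\beta_0$, and the claim follows. From now on $\beta=\beta_0$.

\sk

\emph{Step 3: propagation of the defect.} Suppose that the proposition fails. Then $\hS[\zeta\wedge e]\le f^{\beta+2c'}$ for some $c'\in(0,c/4)$. Extend $\C e$ to an isotropic line subbundle of $E\otimes\C$, and put $K=\hS[V\wedge e]$. The tensor $J=\hS(V,\cdot,\bar V,\cdot)$ and its derivatives are $\preceq f^\beta$. By \eqref{eq-V}, we have $(\nabla\hS)(V,\cdot,\cdot,\cdot)=-\hS(\nabla V,\cdot,\cdot,\cdot)$ up to an error $\preceq f^{\beta/2+c}$. Therefore
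\[
\Box J=(\Box\hS)(V,\cdot,\bar V,\cdot)+2\sum_j\hS(\nabla_jV,\cdot,\nabla_j\bar V,\cdot)
\]
up to an error $\preceq f^{\beta+c}$. The derivatives of the projection onto $\C e$ are $\preceq f^c$. With $\langle\cdot,\cdot\rangle$ extended complex bilinearly, it follows that
\[
\Box K\ge C^{-1}|\langle\nabla V,e\rangle|^2-CK-f^{\beta+2c'} .
\]
We apply \eqref{eq-lower} and Lemma \ref{lem-source} to $K+f^{\beta+2c'}$. On any fixed ball at time $-\sigma/\ell$, with $\sigma$ large, this gives
\begin{equation}\label{eq-defect}
K+|\langle\nabla V,e\rangle|^2\preceq f^{\beta+c'} .
\end{equation}

\sk

\emph{Step 4: an identity on a two-sphere.} At this time $F$ has a frame which is parallel up to $\preceq f^c$. The dual one-forms are exact up to the same error. A common level set of their primitives is a sphere $\Sigma$ near $x$, which is tangent to $E$ up to $\preceq f^c$, with all derivatives. Let $e'$ be a unit isotropic tangent vector of $\Sigma$ with $|e'-e|\preceq f^c$. The function $h=\langle\nabla_{e'}V,\bar e'\rangle$ does not depend on the phase of $e'$. We have
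\[
dV^\flat(e',\bar e')=h-\langle\nabla_{\bar e'}V,e'\rangle .
\]
By Stokes' theorem and \eqref{eq-defect}, the mean value $h_0$ of $h$ satisfies $|h_0|^2\preceq f^{\beta+c'}$.

Solve $\Delta_\Sigma\psi=-2(h-h_0)$, and put $w=(\partial_{\bar e'}\psi)\,e'$ and $Z=V+w$. Then $|w|\preceq f^{\beta/2}$. By \eqref{eq-V} and \eqref{eq-defect}, $|\nabla_{e'}Z|^2\preceq f^{\beta+c'}$. Integration by parts and the first Bianchi identity give
\[
\int_\Sigma\Rm[Z\wedge\bar e']-\Rm[Z\wedge e']=\int_\Sigma|\nabla_{e'}Z|^2-|\nabla_{\bar e'}Z|^2 .
\]
Up to sign, the integrand on the left is $\Rm(e',\bar e',Z,\bar Z)$. By \eqref{eq-S}, replacing $\Rm$ by $\hS$ changes it by $\preceq\delta f^{\beta/2}+\delta^2+f^{1+2c}\preceq f^{\beta+c}$. Now $Z\wedge e'=V\wedge e'$, so $\hS[Z\wedge e']\preceq f^{\beta+c'}$. By \eqref{eq-V}, $\hS[Z\wedge\bar e']$ is at least $\hS[V\wedge\bar e]$ up to an error $\preceq f^{\beta+c}$. We conclude that
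\[
\int_\Sigma\hS[V\wedge e]+\hS[V\wedge\bar e]\preceq f^{\beta+c'} .
\]
The integrand equals $\hS[V\wedge e_1]+\hS[V\wedge e_2]$. By Proposition \ref{prop-mixed} with $W=E$ and by Step 2, it is $\succeq f^\beta$. This is a contradiction.
\end{proof}

\subsection{The conclusion of the proof of Proposition \ref{prop-key}}
Let $d$ be the rank of the Ricci tensor of the limit model at $x$. We prove \eqref{eq-goal} in three cases.

\begin{proof}[Proof of Proposition \ref{prop-key}]
\emph{Case 1: $d\ge3$.} By \eqref{eq-sharpbound} and Lemma \ref{lem-algebra}, $\hS\asymp\bar A$, with $\bar A$ as in \eqref{eq-blocks} and $k\asymp1$. Hence $\hP\asymp g_{E'}\oplus\hP|_{F'}$. Proposition \ref{prop-mixed} with $W=E'$ gives $\alpha\succeq\hP|_{F'}$. Moreover,
\begin{equation}\label{eq-FF}
\hS\succeq\hS^\#\succeq(g_{E'}\otimes\hP|_{F'})^\#\ge\hP|_{F'}\wedge\hP|_{F'} .
\end{equation}
So $\hS$ dominates each of the three blocks of $\hP\wedge\hP$, which is \eqref{eq-goal}.

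\sk

\emph{Case 2: $d=2$ and $\lambda(x)\le f^{2c}$ for some $c>0$.} Apply Lemma \ref{lem-algebra} with $\omega_2$ the top eigenvector of $\hS$. By \eqref{eq-null}, the projection of any $\zeta\in F\otimes\C$ to $E'$ has squared norm at most $C\lambda\hP[\zeta]$. So Proposition \ref{prop-sheet} remains true with $E',F'$ in place of $E,F$. The two weight spaces of $SO(E')$ in $(E'\wedge F')\otimes\C$ are $\bar A$-orthogonal. Hence $\hS\succeq g_{E'}\otimes\hP|_{F'}$, and \eqref{eq-FF} holds again.

It remains to treat the unit form $\sigma$ of $E'$. For $\psi\in\Lambda^2F'$, \eqref{eq-bianchi} gives $\bar A(\sigma,\psi)^2\preceq(\hP|_{F'}\wedge\hP|_{F'})[\psi]$. Therefore, for real $r$,
\[
r^2\le C\bar A[r\sigma+\psi]+C\bar A(\sigma,\psi)^2\preceq\hS[r\sigma+\psi],
\]
by \eqref{eq-FF}. This proves \eqref{eq-goal}.

\sk

\emph{Case 3: $d=2$ and $\lambda=\lambda(x)\succeq1$.} Here $\lambda\to0$ and $\lambda^2\ge f$. The hypotheses remain true with $\lambda^2$ in place of $f$, and for this value we are in Case 2. If $e_3$ is a top eigenvector of $\hP|_F$, we obtain
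\[
S+\lambda^2I\ge\lambda^{3/2}(e_1\wedge e_3)\otimes(e_1\wedge e_3).
\]
Let $\omega_3$ be the projection of $e_1\wedge e_3$ to the eigenspaces of $S$ with eigenvalue at least $\lambda^2$. Then $|\omega_3-e_1\wedge e_3|^2\le2\lambda^{1/2}\to0$ and $\hS\succeq\omega_3\otimes\omega_3$. So Lemma \ref{lem-algebra} applies with $d=3$ and $\Lambda\preceq1$, and we conclude as in Case 1.
\end{proof}

\section{Ancient solutions and canonical neighborhoods}\label{sec-proofs}

All the results of the introduction follow from the next proposition.

\begin{proposition}\label{prop-gap}
There is $\epsilon_1=\epsilon_1(n)>0$ such that a limit flow all of whose regular points are $\epsilon_1$-canonical is a model.
\end{proposition}

\begin{proof}
Consider the set of $\delta\in(0,\delta_0]$ for which $S_\delta\ge0$ on the regular part. It is relatively closed, and it contains $\delta_0$ if $\epsilon_1$ is small. For $\delta$ in this set, $S_\delta/R$ is uniformly positive. Otherwise we could pass to a smooth limit of the neighborhoods $\cP(x_j,L)$ of a minimizing sequence, and this limit would contradict Theorem \ref{thm-strict}. So the set is also open. Letting $\delta\to0$ gives $\Rm\ge0$.

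By (B1), for each $\tau$ there is a regular point $y$ at time $-\tau$, within distance $C\sqrt\tau$ of $z_\tau$, with $R(y)\le C/\tau$. Since $y$ is canonical, $\vol B(y,\sqrt\tau)\ge c\tau^{n/2}$. By (B2), $\cN_\infty\ge-C_n$.

A tangent flow at $-\infty$ is therefore a soliton with $\Rm\ge0$, whose regular points are $2\epsilon_1$-canonical. It is smooth, because $\rho\ge cR^{-1/2}$ and $R$ is locally bounded. Hence it belongs to a finite list which depends only on $n$. By the compactness in Theorem \ref{thm-models}, a member of this list which is not a round cylinder has a point which is not $2\epsilon_1$-canonical, if $\epsilon_1$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
We claim that for small $\delta_n$ every regular point of a non-Euclidean member of $\cC_{\delta_n}$ is $\epsilon_1$-canonical. Otherwise take counterexamples $x_j$ with $\delta_j\to0$, and normalize $\rho(x_j)=1$. A subsequence converges to a member of $\cC_0$. By the proof of Proposition \ref{prop-smooth}, the convergence is smooth up to time $0$, so the limit is not Euclidean. It is a model by Theorem \ref{thm-models}, which is a contradiction.

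By Proposition \ref{prop-gap}, every non-Euclidean member of $\cC_{\delta_n}$ is a model. This gives (ii). It also gives (i), where noncollapsing follows from the entropy bound. In (iii) we have $\rho(x_i)/r_i\to0$. The flows rescaled to $\rho(x_i)=1$ thus form a $\delta_n$-admissible sequence. Each subsequential limit is a model, and the convergence is smooth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-mp}]
We may assume that $\epsilon$ is small and that $4\epsilon\le\epsilon_1$. Suppose that there are counterexamples $\cU_i$ with $\eta_i\to0$. Consider the infimum of the times at which the conclusion fails. Close to this time we find $x_i\in\cU_i$ which is not $\epsilon$-canonical, such that all points of $\cU_i$ up to the time of $x_i$ are $2\epsilon$-canonical.

A backward path from $x_i$ can leave $\cU_i$ only through an $\eta_i$-canonical point. Hence, for every $L$ and large $i$, all points of $\cP(x_i,L)$ are $2\epsilon$-canonical. Normalize $R(x_i)=1$. By (B1) and the compactness of the models, each of these points has a point with at most half of its scalar curvature at bounded $G$-distance in its past. So the lengths of the time intervals tend to infinity.

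The flows therefore subconverge to a limit flow. Its regular time slices are connected, so each regular point can be reached from the base point by a backward path in the regular part. All regular points are thus $4\epsilon$-canonical. By Proposition \ref{prop-gap} the limit is a model. The convergence is smooth, so $x_i$ is $\epsilon$-canonical for large $i$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\eta$ be the constant of Theorem \ref{thm-mp} for $\epsilon=\epsilon_1/2$. In both parts it suffices to show that all points with small $\rho$ are $\epsilon$-canonical. Indeed, every limit at points with $\rho\to0$ is then a model, by Proposition \ref{prop-gap}.

(i) Put $t(p)=(1-\theta)m/(2R(p,0))$. Choose $\theta$ small in terms of $\eta$, and then $\eta_n$ small. By pseudolocality and the uniqueness of the flow from the cylinder \cite{CZ}, the flow near $p$ stays close to the shrinking cylinder for $t\le t(p)$, as long as it exists. Moreover $(p,t(p))$ is $\eta$-canonical if $t(p)<T$. Apply Theorem \ref{thm-mp} to $\cU=\{(p,t):t(p)\le t\le T'\}$ for each $T'<T$. Outside these sets $\rho$ is bounded below.

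(ii) Choose a small $r$ such that all points of the given flow with $\rho\le2r$ are $\eta/4$-canonical. Then choose $\theta$ small in terms of $r$ and $\eta$. For initial metrics close to $g_0$, the points with $\rho\in[r/2,3r/2]$ and $t\le T-\theta$ are $\eta/2$-canonical, by smooth dependence. By (B2), the points with $\rho=r$ are $\eta$-canonical for $t\le T+\theta$. Apply Theorem \ref{thm-mp} to $\cU=\{\rho\le r,\ t\le T'\}$, for each $T'\le T+\theta$ before the singular time.
\end{proof}

\appendix

\section{Volume comparison on incomplete manifolds}

We do not know a priori that minimizing geodesics avoid the singular set of a limit flow. We therefore derive the Bishop--Gromov inequality from a gradient estimate of Cheng--Yau type. The singular set is removed in the usual way, by the refined Kato inequality.

\begin{lemma}\label{lem-BG}
Let $(M^n,g)$, $n\ge3$, be connected, with $\Ric\ge0$ and $\vol B(y,r)\le Cr^n$. Let $\rho>0$ be a $1$-Lipschitz function such that $\rho^{-p}$ is integrable on bounded sets for all $p<4$. Suppose that closed bounded sets on which $\rho$ is bounded away from zero are compact. Then $r^{-n}\vol B(y,r)$ is nonincreasing for every $y\in M$.
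\end{lemma}

\begin{proof}
Let $d=d(y,\cdot)$. Let $\chi_\sigma$ be a cutoff function of $\rho/\sigma$ which is $0$ for $\rho\le\sigma$ and $1$ for $\rho\ge2\sigma$. As $\sigma\to0$ we have $\nabla\chi_\sigma\to0$ in $L^p$ on bounded sets, for all $p<4$. It suffices to show that $\Delta d\le(n-1)/d$ weakly on $M\setminus\{y\}$, since we can then test this inequality with $\chi_\sigma$ times a function of $d$.

Fix $\beta>(n-1)/2$, a small $\epsilon>0$ and a large $\lambda$. Let $u$ minimize $\int|\nabla u|^2+\lambda^2u^2$ on $M\setminus B(y,\epsilon)$, with boundary value $e^{-\lambda\epsilon}$. Put $h=-\log u\ge\lambda\epsilon$ and $w=|\nabla h|$. Then $\Delta h=w^2-\lambda^2$. Take $\mu=\lambda+\beta'/\epsilon$ with $(n-1)/2<\beta'<\beta$. The barrier $e^{-\mu(d-\epsilon)}-e^{-\mu\epsilon}$ shows that $w\le\lambda+\beta/\epsilon$ on $\partial B(y,\epsilon)$.

\sk

\emph{The function $w$ is bounded.} Fix $\alpha\in(\frac{n-2}{n-1},1)$. The Bochner formula and the refined Kato inequality give
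\begin{align*}
\Delta|\nabla u|^\alpha&\ge\alpha\lambda^2|\nabla u|^\alpha-C\lambda^4u^\alpha w^{\alpha-2},\\
\Delta u^\alpha&=\alpha\lambda^2u^\alpha-\alpha(1-\alpha)u^\alpha w^2 .
\end{align*}
So for a large dimensional constant $K$, the function $V=(|\nabla u|^\alpha-(K\lambda u)^\alpha)_+$ satisfies $\Delta V\ge\alpha\lambda^2V$ and vanishes on $\partial B(y,\epsilon)$. Choose $s>1$ with $\alpha s<1$. Test this inequality with $V^{s-1}\chi_\sigma^2e^{-2d}$. For large $\lambda$ we get
\[
\int V^s\chi_\sigma^2\varphi^2\le C\int V^s\bigl(\varphi^2|\nabla\chi_\sigma|^2+e^{-2d}\mathbf 1_{\{d\ge L\}}\bigr),
\]
where $\varphi$ is $e^{-d}$ cut off between $d=L$ and $d=L+1$. We have $V^s\in L^{2/(\alpha s)}$, and $2/(\alpha s)>2$. So the right side tends to zero as $\sigma\to0$ and then $L\to\infty$. Hence $w\le K\lambda$.

\sk

\emph{The sharp bound.} Let $\cL=u^{-2}\operatorname{div}(u^2\nabla\,\cdot\,)$ and $\nu=\nabla h/w$. The Bochner formula gives
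\[
w\,\cL w\ge\frac{(w^2-\lambda^2-\partial_\nu w)^2}{n-1},\qquad \cL h^{-1}=\frac{w^2+\lambda^2}{h^2}+\frac{2w^2}{h^3}.
\]
Put $W=w-\lambda-\lambda\beta/h$. Where $W>0$ we obtain, for any $\theta\in(0,1)$,
\[
\cL W\ge\frac{(1-\theta)(w^2-\lambda^2)^2}{(n-1)w}-\frac{\lambda\beta(w^2+\lambda^2)}{h^2}\Bigl(1+\frac2h\Bigr)-C_\theta|\nabla W|^2 .
\]
There $\lambda\beta/h<w-\lambda\le K\lambda$. Since $2\beta>n-1$, the first term dominates the second if $\theta$ is small and $\lambda\epsilon$ is large. Thus $(e^{C_\theta W}-1)_+$ is a bounded subsolution of $\cL$ which vanishes on $\partial B(y,\epsilon)$. As $u^2$ is integrable, the Caccioppoli inequality with the same cutoff functions shows that it is zero. Therefore
\[
|\nabla(h/\lambda)|\le1+\frac\beta h,\qquad \Delta(h/\lambda)\le\frac{2\beta}{h/\lambda}\Bigl(1+\frac\beta{2h}\Bigr).
\]

Let $\lambda\to\infty$. The first inequality gives $\limsup h/\lambda\le d$. For $\theta<1$, Agmon's estimate bounds $\int e^{2\theta\lambda d}u^2$ independently of $\lambda$. Together with the Lipschitz bound, this gives $\liminf h/\lambda\ge d$. So $h/\lambda\to d$ locally uniformly, and $\Delta d\le2\beta/d$ outside $B(y,\epsilon)$. Finally let $\epsilon\to0$ and $\beta\to(n-1)/2$.
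\end{proof}

\begin{thebibliography}{BDNS}

\bibitem[ADS]{ADS} S. Angenent, P. Daskalopoulos, N. Sesum, \emph{Unique asymptotics of ancient compact non-collapsed solutions to the 3-dimensional Ricci flow}, arXiv:1906.11967.

\bibitem[Ba1]{Ba1} R. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[Ba2]{Ba2} R. Bamler, \emph{Compactness theory of the space of super Ricci flows}, Invent. Math. 233 (2023).

\bibitem[Ba3]{Ba3} R. Bamler, \emph{Structure theory of non-collapsed limits of Ricci flows}, arXiv:2009.03243.

\bibitem[Ba4]{Ba4} R. Bamler, \emph{On the fundamental group of non-collapsed ancient Ricci flows}, arXiv:2110.02254.

\bibitem[BCW]{BCW} R. Bamler, E. Cabezas-Rivas, B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).

\bibitem[BL1]{BL1} R. Bamler, Y. Lai, \emph{Classification of ancient cylindrical mean curvature flows and the Mean Convex Neighborhood Conjecture}, arXiv:2512.24524.

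\bibitem[BL2]{BL2} R. Bamler, Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.

\bibitem[BW]{BW} C. B\"ohm, B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).

\bibitem[Br1]{Br1} S. Brendle, \emph{Ancient solutions to the Ricci flow in dimension 3}, Acta Math. 225 (2020).

\bibitem[Br2]{Br2} S. Brendle, \emph{Ricci flow with surgery on manifolds with positive isotropic curvature}, Ann. of Math. 190 (2019).

\bibitem[BDNS]{BDNS} S. Brendle, P. Daskalopoulos, K. Naff, N. Sesum, \emph{Uniqueness of compact ancient solutions to the higher dimensional Ricci flow}, arXiv:2102.07180.

\bibitem[BDS]{BDS} S. Brendle, P. Daskalopoulos, N. Sesum, \emph{Uniqueness of compact ancient solutions to three-dimensional Ricci flow}, Invent. Math. 226 (2021).

\bibitem[BN]{BN} S. Brendle, K. Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).

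\bibitem[BT]{BT} S. Brendle, R. Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions}, arXiv:2610.02325.

\bibitem[CW]{CW} E. Cabezas-Rivas, B. Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. 17 (2015).

\bibitem[CC]{CC} H.-D. Cao, B. Chow, \emph{Compact K\"ahler manifolds with nonnegative curvature operator}, Invent. Math. 83 (1986).

\bibitem[CZ]{CZ} B.-L. Chen, X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[DDSZ]{DDSZ} P. Daskalopoulos, W. Du, N. Sesum, Z. Zhao, \emph{Unique asymptotics of $SO(k)\times SO(n-k+1)$ symmetric ancient ovals of Ricci flow}, arXiv:2607.03383.

\bibitem[De]{De} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.

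\bibitem[Fa]{Fa} H. Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.

\bibitem[Ha1]{Ha1} R. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem[Ha2]{Ha2} R. Hamilton, \emph{The formation of singularities in the Ricci flow}, Surveys in Differential Geometry II (1995).

\bibitem[Has]{Has} R. Haslhofer, \emph{On $\kappa$-solutions and canonical neighborhoods in 4d Ricci flow}, arXiv:2308.01448.

\bibitem[He]{He} A. G. Hebbar, \emph{$\kappa$-solutions with the round cylinder as an asymptotic shrinker}, arXiv:2605.14905.

\bibitem[HS]{HS} G. Huisken, C. Sinestrari, \emph{Convexity estimates for mean curvature flow and singularities of mean convex surfaces}, Acta Math. 183 (1999).

\bibitem[Iv]{Iv} T. Ivey, \emph{Ricci solitons on compact three-manifolds}, Differential Geom. Appl. 3 (1993).

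\bibitem[Ko]{Ko} B. Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010).

\bibitem[La1]{La1} Y. Lai, \emph{Ricci flow under local almost non-negative curvature conditions}, Adv. Math. 343 (2019).

\bibitem[La2]{La2} Y. Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024).

\bibitem[MM]{MM} M. Micallef, J. D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. 127 (1988).

\bibitem[MW]{MW} O. Munteanu, J. Wang, \emph{Positively curved shrinking Ricci solitons are compact}, J. Differential Geom. 106 (2017).

\bibitem[No]{No} M. H. Noronha, \emph{A splitting theorem for complete manifolds with nonnegative curvature operator}, Proc. Amer. Math. Soc. 105 (1989).

\bibitem[Pe]{Pe} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

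\bibitem[SY]{SY} Y.-T. Siu, S.-T. Yau, \emph{Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. 59 (1980).

\bibitem[Wh]{Wh} B. White, \emph{The nature of singularities in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. 16 (2003).

\end{thebibliography}

\end{document}
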